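# Herringbones, Cake Cutting, and the Query Complexity of Envy-Freeness

Claude

*Autonomous unpublished manuscript*

**Abstract.** An interval can always be cut into $n$ subintervals and shared among $n$ agents without envy. For up to five agents with monotone valuations, a division with envy at most $\epsilon$ can be found with polylogarithmically many queries. The algorithms nest several binary searches, while the known lower bounds account for only one. We determine how much nesting is needed. The optimal number of value queries is $\Theta(\log(1/\epsilon))$ for three agents, and $\Theta(\log^2(1/\epsilon))$ for four or five. The quadratic lower bound holds for randomized algorithms. It places inside the agents' valuations the herringbone functions that Etessami, Papadimitriou, Rubinstein and Yannakakis devised for Tarski fixed points. In the Robertson–Webb model, where valuations are additive and cut queries are allowed, we show that five agents require $\Omega(\log^2(1/\epsilon)/\log\log(1/\epsilon))$ deterministic queries. This is within a $\log\log$ factor of the known upper bound, and separates five agents from four.

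**Keywords.** Envy-free cake cutting, query complexity, Robertson–Webb model, monotone valuations, Tarski's fixed point theorem, nested binary search.

## 1 Introduction

Envy-freeness is a basic standard of fair division: nobody should prefer another person's share to her own. Stromquist [Str80] and Woodall [Woo80] proved that it can be met when the resource is an interval, the *cake*, and every share must be a subinterval. Their proofs are topological, and no finite protocol finds such a division exactly for three agents [Str08]. One therefore allows envy $\epsilon$ and asks how many questions the agents must answer.

For monotone valuations, recent work has nearly located the boundary of tractability. Polylogarithmically many queries suffice for up to five agents [DQS12, HR25, FHLT26, MS26], and polynomially many are needed for seven [MS26]. On the tractable side, however, we know of no previous lower bound above $\Omega(\log(1/\epsilon))$, the cost of one binary search.

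A similar question has been answered for Tarski's theorem. Etessami, Papadimitriou, Rubinstein and Yannakakis [EPRY20] showed that two nested binary searches are optimal on the two-dimensional grid. Their *herringbones* hide a monotone path that carries the solution. Only a query on the path tells in which direction the solution lies, and reaching the path at a new place takes a new binary search. Here we bring this idea to cake cutting. Write $L=\log(1/\epsilon)$.

- **Four or more agents need $\Omega(L^2)$ value queries**, even with randomization (Theorem 4.1). The hidden path becomes the boundary between the intervals that two agents accept and those they reject. Which of the two agents accepts first indicates the direction of the solution.

- **Five agents need only $O(L^2)$ value queries** (Theorem 3.1), and hence so do four. The best previous bound we know of, for either number, is $O(L^3)$ [HR25, MS26]. The saving comes from solving three coupled equations in a single search.

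- **Three agents need only $O(L)$ value queries** (Theorem 3.1). This improves the $O(L^2)$ bound of Deng, Qi and Saberi [DQS12] and matches the known lower bound. Thus the value-query complexity is now determined, up to constant factors, for every $n\le5$.

- **Five additive agents need $\Omega(L^2/\log L)$ Robertson–Webb queries** (Theorem 5.1). Mackenzie and Suzuki [MS26] prove $\Theta(L)$ for four agents, and leave a gap between $\Omega(L)$ and $O(L^2)$ for five. A cut query would expose the path of Theorem 4.1 immediately, so here we hide a path that runs through four cuts simultaneously.

*Prior related work:* Brânzei and Nisan [BN22] proved the $\Omega(L)$ bound in the Robertson–Webb model and matched it for three agents. Hollender and Rubinstein [HR25] gave the first efficient algorithm for four agents. Five agents were handled by Filos-Ratsikas, Hollender, Latifian and Tyrovolas [FHLT26] and by Mackenzie and Suzuki [MS26].

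Our five-agent algorithm follows the plan of [MS26]: keep two "private" pieces assignable, and track the winding number of the demand for three "public" ones. Planar bisection of this kind goes back to [DQS12]. Our addition is Lemma 3.2, which eliminates candidate solutions in the spirit of Chen, Li and Yannakakis [CLY24]. The interpolation step and the addition of an agent follow [HR25]. Medians of the agents' marks appear in [Str80]. Cycles of agents who each want two pieces are used in [Str08, KRS26, MS26], the last two of which also sum the envy inequalities. The adversary of Section 5 adapts the "decisive query" charging argument of [EPRY20, Section 4.1].

Section 2 gives definitions and two reductions. Section 3 contains the algorithms, Sections 4 and 5 the lower bounds, and Section 6 some open questions.

## 2 Basics

A *valuation* assigns a value $v(a,b)\ge0$ to each interval $[a,b]\subseteq[0,1]$, with $v(a,b)=0$ when $b\le a$. It is *monotone* if enlarging an interval never lowers its value. A division has cuts $0=x_0\le x_1\le\dots\le x_n=1$. Its $j$-th piece is $[x_{j-1},x_j]$, and each agent receives one piece. It is *$\epsilon$-envy-free* if no agent values another piece more than $\epsilon$ above her own.

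In the *value-query model*, valuations are monotone and 1-Lipschitz in each endpoint, and a query returns $v_i(a,b)$. A cake of length $T$ with Lipschitz constant $\Lambda$ can be rescaled to this form, which divides $\epsilon$ by $\Lambda T$.

In the *Robertson–Webb model*, valuations are nonatomic probability measures. Besides value queries there are *cut queries*, which return the leftmost $b$ such that $v_i(a,b)$ has a prescribed value. In both models only queries are charged.

A *herringbone* on $[N]^2$ is specified by a monotone lattice path from $(1,1)$ to $(N,N)$ and a point on it, which is the fixed point. Every other point of the path maps to its neighbor on the path in the direction of the fixed point. Points above the path move by $(+1,-1)$, and points below it by $(-1,+1)$.

**Theorem 2.1** ([EPRY20, Theorem 4.1], whose hard distribution consists of herringbones). *Let $N$ be a fourth power. A randomized algorithm that finds the fixed point of every herringbone on $[N]^2$ makes $\Omega(\log^2N)$ queries in expectation on one of them.*

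A fixed point can be checked with one query, so the same bound holds for success probability $2/3$.

**Proposition 2.2** (cf. [HR25]). *In the value-query model, the problem for $n$ agents with envy $\epsilon$ reduces, query for query, to the problem for $n+1$ agents with envy $\Omega(\epsilon^2/n)$.*

*Proof.* Let $\kappa=\epsilon/4\le1/4$ and extend the cake to $[0,2]$. The new agent values $[a,b]$ at $|[a,b]\cap[1,2]|$. Old agent $i$ values it at
$$v_i(\min(a,1),\min(b,1))+\kappa\,|[a,b]\cap[0,1]|+\tfrac2\kappa\min\{(1-a)_+,(b-\tfrac74)_+\}.$$
These valuations are monotone and $O(1/\epsilon)$-Lipschitz.

Consider a division with envy at most $\kappa/(2n+2)$. Everyone receives positive value. So every old agent's piece starts to the left of $1$, the new agent's piece ends to the right of $1$, and hers is the last piece. We have $x_n\le7/4$, since otherwise she envies piece $n$. Hence the third term vanishes on the first $n$ pieces.

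Also $x_n>1-\kappa$, since otherwise the last piece is worth at least $2$ to each old agent, while her own is worth at most $1+\kappa$. Moving $x_n$ to $1$ now gives a division of the original cake with envy at most $3\kappa$. ∎

Both lower bounds use instances of the following form. The cake contains disjoint unit intervals $K_1,\dots,K_n$, in this order, called *cores*. Put $m_j(I)=|I\cap K_j|$. The agents are the edges $jl$ of a Hamiltonian cycle on $[n]$. The instance is *cyclic* if each agent $jl$ has
$$\max\{m_j(I),m_l(I)\}\le v_{jl}(I)\le m_j(I)+m_l(I)+0.01 .$$

**Lemma 2.3.** *Consider a division of a cyclic instance with $n\le5$ and envy at most $0.001$. Then piece $j$ contains more than $3/5$ of $K_j$. Moreover, either every agent $jl$ gets piece $j$, or every agent $jl$ gets piece $l$.*

*Proof.* There are only $n-1$ cuts, so some core $K_{j_0}$ lies within one piece $I_0$. One of its two agents does not own $I_0$. List the cycle as $j_0,j_1,\dots$ so that she is the agent of $j_0$ and $j_1$.

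Suppose that $I_r$ contains at least $1-\theta_r$ of $K_{j_r}$ and is not owned by the agent of $j_r$ and $j_{r+1}$. Her own piece $I_{r+1}$ has value at least $1-\theta_r-0.001$ and contains at most $\theta_r$ of $K_{j_r}$. It therefore contains at least $1-\theta_{r+1}$ of $K_{j_{r+1}}$, where $\theta_{r+1}=2\theta_r+0.011$. The next agent does not own it, so the argument repeats.

Since $\theta_0=0$, we have $\theta_5=0.341$. Thus $I_1,\dots,I_n$ have different owners, and each contains more than $3/5$ of a different core. Their order on the cake is that of the cores. ∎

## 3 Upper bounds for three and five agents

**Theorem 3.1.** *An $\epsilon$-envy-free division can be found deterministically with $O(\log(1/\epsilon))$ value queries for three agents, and with $O(\log^2(1/\epsilon))$ value queries for four or five agents.*

By Proposition 2.2 it suffices to treat three and five agents.

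### A piecewise-linear surrogate

Let $N=\lceil10/\epsilon\rceil\ge10$ and stretch the cake to $[0,N]$. At integer points put $u_i(a,b)=\lfloor N^2v_i(a/N,b/N)\rfloor$. Split each unit square by its diagonal parallel to $a=b$, and interpolate linearly on the triangles. For all real $a,b$ define
$$W_i(a,b)=u_i(\bar a,\bar b)+b-a,$$
where the bar clamps a number to $[0,N]$.

An evaluation of $W_i$ costs three queries. The function increases in $b$ and decreases in $a$, at rates between $1$ and $\Lambda=N+1$. It is positive exactly when $b>a$. On genuine intervals it is within $4N$ of $N^2v_i(a/N,b/N)$.

We let the cuts be arbitrary reals, with $x_0=0$ and $x_n=N$, and write $V^i_j=W_i(x_{j-1},x_j)$. It suffices to find cuts and an assignment with envy at most $1$ in these units. Indeed, every agent's best piece is worth at least $N/5\ge2$. So all assigned pieces then have positive length, and the true envy is at most $(8N+1)/N^2\le\epsilon$.

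### Three equations in one search

**Lemma 3.2.** *Let $p,q,r:\mathbb R^3\to\mathbb R$ have the following properties.*

- *$p$ is strictly decreasing in $x_1$, strictly increasing in $x_2$, and nondecreasing in $x_3$.*
- *$q$ is nonincreasing in $x_1$, strictly decreasing in $x_2$, and strictly increasing in $x_3$.*
- *$r$ does not depend on $x_2$, is nondecreasing in $x_1$ and $x_3$, and is strictly increasing in a known one of them.*

*Then they have at most one common zero. If a given finite set $\mathcal C$ contains it, it can be found with $O(1+\log|\mathcal C|)$ evaluations.*

*Proof.* Let $x^*$ be a common zero, let $x\ne x^*$, and put $y=x^*-x$. The hypotheses are preserved when both the arguments and the values are negated. So it suffices to consider two cases.

(a) *If $p(x)\le0$ and $q(x)\le0$, then $y_1<0$ or $y_3>0$.* Suppose that $y_1\ge0\ge y_3$. From $p(x^*)\ge p(x)$ we get $y_2\ge0$, strictly if $y_1>0$. From $q(x^*)\ge q(x)$ we then get $y_2=y_3=0$. Hence $y=0$, a contradiction.

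(b) *If $p(x)<0<q(x)$, then $y_2>0$ or $y_1y_3>0$.* Suppose that $y_2\le0$. If $y_1\ge0\ge y_3$, then $p(x^*)<0$. If $y_1\le0\le y_3$, then $q(x^*)>0$. Both are impossible.

Now use $r$. If $r(x)<0$, one of $y_1,y_3$ is positive. If $r(x)>0$, one of them is negative. If $r(x)=0$, then $y_1y_3\le0$. Combining these facts with (a) and (b) gives:

| | case (a) | case (b) |
|---|---|---|
| $r(x)<0$ | $y_3>0$ | two of $y_1,y_2,y_3$ are positive |
| $r(x)>0$ | $y_1<0$ | two of $-y_1,y_2,-y_3$ are positive |
| $r(x)=0$ | $y_3>0$ if $r$ is strict in $x_1$; $y_1<0$ if it is strict in $x_3$ | $y_2>0$ |

A second common zero would satisfy both the bottom-left entry and its mirror image, which is impossible.

To find $x^*$, evaluate at the coordinatewise median $x$ of the remaining candidates. Unless $x$ is the zero, discard the candidates that violate the relevant entry. Each of the six inequalities $\pm y_k>0$ holds for at most half of the candidates. So two out of three of them hold for at most $3/4$ of the candidates, and every evaluation discards at least a quarter. ∎

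In our applications $p,q,r$ are built from the $W_i$ by differences, maxima and order statistics, with parameters whose denominators are $N^{O(1)}$. So $\mathbb R^3$ is covered by polyhedra on which all three are affine. After clearing denominators, all defining constraints have integer coefficients of size $N^{O(1)}$. The unique zero is the only point of such a polyhedron satisfying $p=q=r=0$. It is therefore the unique solution of three linear equations with such coefficients. Let $\mathcal C$ be the set of all these solutions, which has $N^{O(1)}$ elements. Then **a zero is found exactly with $O(\log N)$ queries.**

Moreover, in our applications $p$ grows at rate at least $1$ in $x_2$, and $q$ at rate at least $1$ in $x_3$. Hence $p=q=0$ has exactly one solution for each $x_1$. To see this, solve $p=0$ for $x_2$, which is a continuous nonincreasing function of $x_3$. Along this curve $q$ grows at rate at least $1$.

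### Three agents

For cuts $z_1,z_2$ let
$$\alpha=\operatorname{median}_i\,(V_1^i-V_3^i),\qquad \beta=\max_i\,\bigl(V^i_2-\max(V^i_1,V^i_3)\bigr).$$
Apply Lemma 3.2 to $p=\alpha(x_2,x_3)-x_1$, $q=\beta(x_2,x_3)$ and $r=x_1$. With $O(\log N)$ queries we obtain cuts at which $\alpha=\beta=0$.

Give the middle piece to an agent attaining the maximum in $\beta$. Each of the other two has an outer piece as a favorite. Since the median is zero, they can be named so that one has $V_1\ge V_3$ and the other has $V_3\ge V_1$. Giving them these pieces leaves no envy.

### Five agents: a surface of divisions

Call pieces 2 and 3 *private*, and pieces 1, 4 and 5 *public*. Put $P^i=\max(V^i_1,V^i_4,V^i_5)$. Let $p$ be the second largest of the numbers $V_2^i-P^i$, and $q$ the second largest of the numbers $V^i_3-P^i$. For fixed $x_4$, these satisfy the hypotheses of Lemma 3.2.

For $(s,t)\in[0,N]^2$, let $x(s,t)$ be the unique vector with $x_1=s$, $x_4=t$ and $p=q=0$. It costs $O(\log N)$ queries, using $r=x_1-s$.

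**Claim 3.3.** *At $x(s,t)$, the private pieces can be given to two distinct agents as overall favorites, so that each remaining agent has a public overall favorite.*

*Proof.* For each private piece, at most one agent strictly prefers it to her best public piece, and at least two weakly do. Give every agent with such a strict preference her better private piece. These choices do not conflict. Give each private piece that is left to an unserved agent who weakly prefers it to her best public piece. One exists, because at most one agent has been served. ∎

**Claim 3.4.** *If $s$ and $t$ change by at most $h$, every $V^i_j$ at $x(s,t)$ changes by at most $8\Lambda^3h$. For fixed $t$, the cut $x_3$ is strictly increasing in $s$.*

*Proof.* With $x_2,x_3$ held fixed, $p$ and $q$ change by at most $2\Lambda h$. The displacement $(y_2,y_3)$ must undo these changes. If $y_2y_3\ge0$, it changes $p$ by at least $|y_2|$. Otherwise it changes $q$ by at least $|y_2|$. Hence $|y_2|\le2\Lambda h$. Considering $q$ again, $|y_3|\le2\Lambda h+\Lambda|y_2|\le4\Lambda^2h$. This gives the first statement.

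The second follows from case (a) of Lemma 3.2, whose proof does not involve $r$. ∎

Fix a rule for choosing the two owners in Claim 3.3, and break ties among public pieces by index. Let $\nu_j$ count the agents whose favorite public piece is $j$. Let $\mu_j$ count only the three non-owners among them. Define
$$g(s,t)=5\mu+\nu\in\mathbb Z^{\{1,4,5\}} .$$
This point lies in the triangle of nonnegative vectors with sum $20$. Fix a point $c$ of the triangle with all coordinates greater than $6$, lying on no line through two of the triangle's integer points.

Place a grid of mesh $h=1/(16\Lambda^3)$ on $[0,N]^2$. The *angle* of a directed grid edge is the signed angle at $c$ between the values of $g$ at its ends. Angles add along paths, and around a closed path they give a winding number.

We use one fact repeatedly. **If $\nu_j\le1$ along a path, for some fixed $j$, then its angle is determined by the values of $g$ at its two ends.** The reason is that $g_j\le6<c_j$ throughout, so the path stays in a half-plane that avoids $c$.

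**Claim 3.5.** *We have $\nu_1=0$ on the side $s=0$, $\nu_5=0$ on the side $t=N$, and $\nu_4=0$ on the other two sides. Consequently the boundary of the square has winding number $\pm1$.*

*Proof.* All $P^i$ are nonnegative, so $p=q=0$ gives $s\le x_2\le x_3$.

In fact every $P^i$ is positive. This is clear unless $s=0$ and $t=N$. In that case $x_3\ge N$ would make all $P^i$ zero, forcing $x_3=x_2=0$. So $x_3<N$ and $V_4^i>0$.

Hence a public piece of nonpositive length is nobody's favorite. This applies to piece 1 when $s=0$, to piece 5 when $t=N$, and to piece 4 when $s\ge t$. Thus $g$ maps three consecutive arcs of the boundary into the three sides of the triangle, and their endpoints to its corners. ∎

**Claim 3.6.** *After $O(\log N)$ queries spent on a grid row, the angle of any segment of that row is determined by the values of $g$ at its ends.*

*Proof.* By Claim 3.4, each of the fifteen functions $V_1^i-V_4^i$, $V^i_1-V^i_5$ and $V^i_5-V^i_4$ is continuous and strictly increasing along the row. The ends of the row show whether it has a zero. If it does, find the zero with Lemma 3.2, taking that function as $r$.

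Evaluate $g$ at the ends of the row and at all grid points within distance $h$ of a zero. This leaves $O(1)$ stretches between evaluated points, and on each of them $\nu$ is constant. Five agents have only three public pieces to choose from, so on each stretch some $\nu_j$ is at most $1$. ∎

### Completing the proof

Bisect the square by rows, keeping a strip with nonzero winding number. Claim 3.6 gives the angles of its horizontal sides, and Claim 3.5 those of its vertical sides. Once the strip has height $h$, bisect it by columns. Each step then needs two new values of $g$. After $O(\log N)$ steps, costing $O(\log N)$ queries each, we reach a cell with nonzero winding number.

The point $c$ is a convex combination of the values of $g$ at the four corners of this cell. At each corner, let the owners choose their private pieces and the others their public favorites. Averaging these choices with the same coefficients gives a fractional assignment. Each agent has total weight $1$, and so does each private piece. A nonempty set $A$ of public pieces has weight
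$$\sum_{j\in A}\bar\mu_j=\frac15\sum_{j\in A}(c_j-\bar\nu_j)>\frac{6|A|-5}{5}>|A|-1 .$$
So any $k$ pieces receive weight from at least $k$ agents. By Hall's theorem, the support of the fractional assignment contains a perfect matching.

In this matching, every agent gets a piece that is her overall favorite at some corner. By Claim 3.4, values at different corners differ by at most $1/2$. The cuts at any one corner therefore give envy at most $1$. This proves Theorem 3.1. ∎

## 4 The four-agent lower bound

**Theorem 4.1.** *For every fixed $n\ge4$, an algorithm that finds an $\epsilon$-envy-free division with probability at least $2/3$ needs $\Omega(\log^2(1/\epsilon))$ value queries.*

By Proposition 2.2 we may take $n=4$. We turn a herringbone on $[N]^2$ into a cyclic instance.

### The basic construction

For $k=2,\dots,2N$, the path has exactly one point with coordinate sum $k$. Let $h(k)$ be its second coordinate minus its first. Interpolate $h$ linearly, and set it to zero outside $[2,2N]$. Then $h$ is 1-Lipschitz and $|h|\le N$.

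Let $k^*$ be the coordinate sum of the fixed point. After querying two corners, we may assume $2<k^*<2N$. Put
$$\tau(k)=\tfrac1{10}\max\{-1,\min\{1,k^*-k\}\},\qquad e(\xi,\zeta)=\zeta-\xi-h\bigl(\tfrac{\xi+\zeta}4\bigr).$$

The cake consists of four cores separated by three *windows*. The windows carry unit-speed coordinates
$$\xi_1\in[0,12N],\qquad \xi_2\in[-12N,12N],\qquad \xi_3\in[-4N,8N].$$
For a point outside window $j$, the coordinate $\xi_j$ is that of the window's nearer end. Let $\omega=0.01$, and let $\langle\cdot\rangle$ clamp a number to $[0,1]$. For an interval $I$ define
$$V_1=m_1(I)(1+\omega/2),\qquad V_4=m_4(I)(1+\omega/2),$$
$$V_2^\pm=m_2(I)\Bigl(1+\omega\bigl\langle\tfrac12+e(\xi_1,\xi_2)\pm\tau(\tfrac{\xi_1+\xi_2}4)\bigr\rangle\Bigr),$$
$$V_3^\pm=m_3(I)\Bigl(1+\omega\bigl\langle\tfrac12-e(\xi_3,\xi_2)\pm\tau(\tfrac{\xi_3+\xi_2}4)\bigr\rangle\Bigr).$$
In $V_j^\pm$, the coordinate $\xi_{j-1}$ is read at the left end of $I$, and $\xi_j$ at its right end. The valuations are
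$$v_{12}=\max(V_1,V_2^+),\quad v_{24}=\max(V_2^-,V_4),\quad v_{43}=\max(V_4,V_3^-),\quad v_{31}=\max(V_3^+,V_1).$$

The terms involving $h$ and $\tau$ have total slope at most $1.1/4$ in each coordinate. So the valuations are monotone and $O(1)$-Lipschitz. The instance is cyclic.

**Claim 4.2.** *A value query can be answered with $O(1)$ queries to the herringbone.*

*Proof.* We must evaluate $\langle\frac12\pm(o-h(k))\pm\tau(k)\rangle$ for known $k$ and $o$. If $k\notin[2,2N]$, both $h(k)$ and $\tau(k)$ are known.

Otherwise, query the grid points whose coordinate sum is $\lfloor k\rfloor$ or $\lceil k\rceil$ and whose coordinate difference is within $3$ of $o$. If we meet the path on both antidiagonals, we learn $h$ and $\tau$ at $\lfloor k\rfloor$ and $\lceil k\rceil$, and hence at $k$.

If we miss it on one of them, then $|o-h(k)|>2$. The answers reveal the sign of $o-h(k)$. If that antidiagonal had no point to query, the sign is known because $o$ lies outside the square. The clamp is then saturated on a known side. ∎

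### Reading off the fixed point

**Claim 4.3.** *Consider a division with envy at most $\delta=10^{-4}$, and let $\xi_j$ be the coordinate of cut $j$. Put $k=(\xi_1+\xi_2)/4$. Then $|k-k^*|<2$ and $|\xi_2-\xi_1-h(k)|<1/2$.*

*Proof.* Evaluate $m_j$ and $V_j$ on piece $j$. By Lemma 2.3, each agent's values for her two pieces are the corresponding $V$'s. Moreover, either
$$V_1\ge V_2^+-\delta,\quad V_2^-\ge V_4-\delta,\quad V_4\ge V_3^--\delta,\quad V_3^+\ge V_1-\delta,$$
or the same inequalities hold with 2 and 3 exchanged.

Put $\Delta_j=V_j^+-V_j^-$, so that $|\Delta_j|\le\omega/5$. In both cases,
$$\min(\Delta_2,\Delta_3)-2\delta\le V_1-V_4\le\max(\Delta_2,\Delta_3)+2\delta. \tag{1}$$
Each $V_j^\pm$ is within $\omega/5+\delta$ of the interval between $V_1$ and $V_4$. By (1), it is thus within $2\omega/5+3\delta<\omega/2$ of both $V_1$ and $V_4$.

Suppose that $m_1<1$ and $m_4<1$. Then $\xi_1=0$ and $\xi_3=8N$. If $\xi_2\ge4N$ then $V_2^\pm=1+\omega$, and otherwise $V_3^\pm=1+\omega$. Either value exceeds $V_1$ by more than $\omega/2$, a contradiction.

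Hence $V_1$ or $V_4$ equals $1+\omega/2$, and all four $V_j^\pm$ lie strictly between $1$ and $1+\omega$. In particular all four clamps are positive, so $e(\xi_1,\xi_2)>-1/2$ and $e(\xi_3,\xi_2)<1/2$. It follows that
$$0\le\xi_1<\xi_2+N+1<\xi_3+2N+2\le10N+2 .$$
No cut can then enter $K_2$ or $K_3$, so $m_2=m_3=1$. The clamps are therefore also below $1$, and both $|e(\xi_1,\xi_2)|$ and $|e(\xi_3,\xi_2)|$ are less than $1/2$.

The function $e$ decreases at rate at least $3/4$ in its first argument. So $k'=(\xi_3+\xi_2)/4$ is within $1/3$ of $k$. Also $\Delta_2=2\omega\tau(k)$ and $\Delta_3=2\omega\tau(k')$.

If $k\le k^*-2$, then (1) gives $V_1>V_4$. Hence $m_4<1$ and $\xi_3=8N$. But then $\xi_2>7N-1$ and $k'>2N$, a contradiction.

If $k\ge k^*+2$, then (1) gives $V_1<V_4$. Hence $m_1<1$ and $\xi_1=0$. But then $|\xi_2|\le\frac12+|\xi_2|/4$, so $k<1$, again a contradiction. ∎

### Completing the proof

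By Claim 4.3, a $\delta$-envy-free division locates the fixed point to within distance $O(1)$, and $O(1)$ further queries find it. After rescaling, $\delta$ becomes $\epsilon=\Theta(1/N)$. Claim 4.2 and Theorem 2.1 now give Theorem 4.1. ∎

## 5 The five-agent lower bound with cut queries

**Theorem 5.1.** *A deterministic Robertson–Webb algorithm that finds an $\epsilon$-envy-free division for five agents needs $\Omega(\log^2(1/\epsilon)/\log\log(1/\epsilon))$ queries. This holds even when all densities are bounded above by an absolute constant.*

The hidden path is now a curve of almost envy-free divisions. To learn the direction of the solution, an algorithm must probe two different cuts at nearly the same point of this curve. Every agent's comparison involves at least three cuts. This leaves an adversary enough freedom to keep such probes apart for a long time.

### The basic construction

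Take five cores separated by windows $Z_1,\dots,Z_4$. The agents index the rows of the following matrix $S$, and the windows index its columns.

| agent | 1 | 2 | 3 | 4 |
|---|---|---|---|---|
| 31 | $-1$ | $-1$ | $2$ | $0$ |
| 14 | $1$ | $0$ | $1$ | $-2$ |
| 42 | $2$ | $-2$ | $-2$ | $2$ |
| 25 | $-2$ | $1$ | $0$ | $1$ |
| 53 | $0$ | $2$ | $-1$ | $-1$ |

All rows and columns sum to zero.

Parametrize $Z_1$ by $t\in[0,2]$, $Z_2$ and $Z_3$ by $t\in[-1,2]$, and $Z_4$ by $t\in[-1,1]$. Column $k$ has a position function $X_k(t)$, which is a fixed translate of $t$ plus a perturbation. For each $i$ with $S_{ik}\ne0$ it also has a function $G_{ik}(t)$, which is $S_{ik}t$ plus a perturbation. The other $G_{ik}$ are zero. All perturbations will be $\frac12$-Lipschitz and vanish at the ends of their windows. We always keep $\sum_iG_{ik}=0$.

Let $\lambda=1/4000$. Agent $i=jl$ has density $1$ on $K_j$ and $K_l$. She assigns mass $\lambda|G_{ik}(t')-G_{ik}(t)|$ to the interval $[X_k(t),X_k(t')]$.

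Let $d_{jl}$ be her value for piece $j$ minus her value for piece $l$. The sign of $S_{ik}$ is the direction in which $d_i$ moves with cut $k$. If each cut $k$ is at $X_k(t_k)$, then up to an additive constant that does not depend on the perturbations,
$$d_i=\lambda\sum_kG_{ik}(t_k). \tag{2}$$
We cancel this constant by spreading extra mass, at most $20\lambda$, uniformly over the middle fifth of one of her cores. Her windows also carry at most $20\lambda$, so the instance is cyclic. Her total mass is a fixed number between $2$ and $3$, so normalization changes $\epsilon$ only by a constant factor.

Let $N=\lfloor\epsilon^{-1/3}\rfloor$ be large, and let $Q\le\log^2N$ be specified later. Put
$$B=100Q^2,\qquad\gamma=1/N,\qquad\sigma=1/N^2,\qquad\eta=\sigma/(100Q).$$
Note that $\epsilon=o(\eta)$.

The adversary maintains a *live interval* $J=[a,b]$, initially $[\frac13,\frac23]$. With $\langle\cdot\rangle$ as in Section 4, define
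$$\alpha_a(t)=\eta\bigl\langle\tfrac{a+\sigma-t}{\sigma}\bigr\rangle,\qquad\beta_b(t)=\eta\bigl\langle\tfrac{t-b+\sigma}{\sigma}\bigr\rangle .$$
For $t\in[0,1]$, the adversary keeps the row sums, in the order of the table, equal to
$$\Bigl(\sum_kG_{ik}(t)\Bigr)_i=\bigl(\alpha_a(t),\,-\alpha_a(t),\,0,\,\beta_b(t),\,-\beta_b(t)\bigr). \tag{3}$$
Initially $\pm\alpha_a$ is placed in column 3, tapering linearly to zero on $[-1,0]$. Likewise $\pm\beta_b$ is placed in column 2, tapering to zero on $[1,2]$.

### Where the solutions lie

For a division, let $t_k$ be the parameter of cut $k$. Put $t_k=-\infty$ or $+\infty$ if the cut is to the left or right of $Z_k$.

**Claim 5.2.** *Suppose that $|J|\ge\gamma$. Every $O(\epsilon)$-envy-free division has $t_1>a$ and $t_4<b$. It cannot have both $t_1>a+\frac23|J|$ and $t_4<a+\frac13|J|$.*

*Proof.* By Lemma 2.3, cut $k$ lies between the middle fifths of $K_k$ and $K_{k+1}$. In this range, $d_i$ is a sum of Lipschitz functions of single cuts. The term for cut $k$ is monotone in the direction of $S_{ik}$, and constant if $S_{ik}=0$. If $S_{ik}\ne0$, its slope inside $Z_k$ is bounded away from zero.

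We also have $\sum_id_i=0$. Inside the windows this follows from (2). Moving a cut into a core changes the $d_i$ of that core's two agents by opposite amounts. By Lemma 2.3, the $d_i$ are all at least $-O(\epsilon)$ or all at most $O(\epsilon)$. Hence every $d_i$ is $O(\epsilon)$.

Suppose that $t_1\le a$. Compare the division with the reference cuts $X_k(t)$, where $t=\max(t_1,0)$, and let $y_k$ be the displacement of cut $k$. By (3), the reference cuts have $d_{42}=d_{25}=d_{53}=0$ and $d_{14}=-\lambda\eta$. Cut 1 either stays put or moves left into $K_1$. This leaves the first three quantities unchanged and cannot increase $d_{14}$. The other reference cuts are at distance $\Omega(1)$ from the ends of their windows.

If $y_2>C\epsilon$ for a large constant $C$, then row 25 forces $y_4<0$, and row 53 then forces $y_3>0$. All three changes in row 42 are now negative, and the first is too large. The case $y_2<-C\epsilon$ is symmetric. So $y_2=O(\epsilon)$. Rows 25 and 53 then give $y_4=O(\epsilon)$ and $y_3=O(\epsilon)$. Hence $d_{14}\le-\lambda\eta+O(\epsilon)$, a contradiction.

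Suppose that $t_4\ge b$, and use the reference parameter $\min(t_4,1)$. Now $d_{31}=d_{14}=d_{42}=0$ and $d_{25}=\lambda\eta$. Moving cut 4 into $K_5$ preserves the first three and cannot decrease $d_{25}$. If $y_1>C\epsilon$, then row 14 forces $y_3<0$, row 42 forces $y_2>0$, and row 31 fails. As before we get $y_1,y_3,y_2=O(\epsilon)$. Hence $d_{25}\ge\lambda\eta-O(\epsilon)$, a contradiction.

For the last assertion, use the midpoint of $J$ as the reference parameter. There all $d_i$ vanish, and we would have $y_1,-y_4\ge\Omega(\gamma)$. Row 14 forces $y_3<0$, and row 25 forces $y_2>0$. Then $d_{31}\le-\Omega(\gamma)$, a contradiction. ∎

### The adversary

A Robertson–Webb query reduces to two *probes*, each of which evaluates or inverts a cumulative distribution function. A probe whose answer is not known in advance prescribes a value for one function $\Phi$ of some column $k$, where $\Phi$ is $X_k$ or some $G_{ik}$. It *lands* at the parameter $t$ where $\Phi$ takes that value.

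The adversary reveals all functions of column $k$ at $t$, and records a *mark* $(k,t)$. Later changes never alter a column at its own marks, so all answers stay valid. Assume that there are at most $Q$ probes.

Marks in different columns are *foreign* to each other, and distances between marks refer to their parameters. For a mark $m$, let $D(m)$ be its distance to the nearest *earlier* foreign mark, or $\infty$ if there is none. Let $R(m)$ be the minimum of $\gamma$ and its distance to the nearest foreign mark currently present.

**Dodging.** Suppose that a probe in column $k$ is about to land at $t\in[\frac14,\frac34]$, at distance less than $R/B$ from a mark $m$ in a column $k'\ne k$, where $R=R(m)$. Among the $Q$ points $t+2jR/B$, for $0\le j<Q$, choose a point $t'$ at distance at least $R/B$ from all marks. It lies within $R/2$ of $m$.

Let $\varphi$ be the tent function centered at $m$, of half-width $R$, with $\varphi(t')=\Phi(t)-\Phi(t')$. Since $\Phi$ is 3-Lipschitz, the slope of $\varphi$ is at most $12Q/B=0.12/Q$.

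If $\Phi=X_k$, add $\varphi$ to it. If $\Phi=G_{ik}$, choose a column $l\notin\{k,k'\}$ with $S_{il}\ne0$, and a row $i'\ne i$ with $S_{i'k}S_{i'l}\ne0$. These exist because every row has at least three nonzero entries, and every two columns have three nonzero rows in common. Add $\varphi$ to $G_{ik}$ and $G_{i'l}$, and subtract it from $G_{il}$ and $G_{i'k}$.

The probe now lands at $t'$. Row sums and column sums are unchanged. Old answers are preserved, because all marks where $\varphi\ne0$ belong to column $k'$.

**Claim 5.3.** *If a mark $m$ lies in $[\frac14,\frac34]$ and $D(m)<\gamma/B$, then some earlier mark $m'$ has $D(m')\le BD(m)$ and lies within $2BD(m)$ of $m$.*

*Proof.* If there was a dodge, let $m_0$ be the mark that caused it. Otherwise let $m_0$ be the nearest earlier mark foreign to $m$. In both cases, just before $m$ was placed, $R(m_0)\le BD(m)<\gamma$, and $m$ lies within $BD(m)$ of $m_0$. So $m_0$ already had a foreign mark within $BD(m)$. Take the later of these two marks as $m'$. ∎

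**Decisive probes.** Call a new mark $m$ *decisive* if $D(m)<B\sigma$ and its distance from $J$ is less than $\gamma$. After answering such a probe, the adversary removes the open $2\gamma$-neighborhood of $m$ from $J$ and keeps the longer remaining interval. As long as $|J|\ge8\gamma$, at least a quarter of $J$ survives. Any two decisive marks are more than $\gamma$ apart.

Between probes, no mark with $D<B\sigma$ is at distance less than $\gamma$ from $J$. By Claim 5.3, every mark placed in $J$ therefore has $D\ge\sigma$. In particular, *foreign marks in $J$ are always at least $\sigma$ apart*.

This separation lets the adversary restore (3) when $J$ shrinks. Suppose that $a$ rises to $a'$. The function $f=\alpha_{a'}-\alpha_a$ is supported in the old $J$. Let
$$\chi(t)=\min\{1,\ \operatorname{dist}(t,\text{marks of column 1 in the old }J)/\sigma\}.$$
Add $f\chi$ to row 31 in column 1, and $f(1-\chi)$ to row 31 in column 3. Subtract the same functions from row 14. Each of the two columns is unchanged at its own marks, and the added slopes are at most $2\eta/\sigma=0.02/Q$. A decrease of $b$ is handled in the same way, using rows 25 and 53 and columns 2 and 4.

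There are at most $Q$ dodges and $Q+1$ shrinkings, including a final one below. So all perturbations remain $\frac12$-Lipschitz.

### Completing the proof

Let $\ell$ be the largest integer with $8B^{\ell+1}\le N$. Then $\ell=\Omega(\log N/\log\log N)$.

Start from a decisive mark and apply Claim 5.3 repeatedly. The $j$-th mark obtained has $D<B^{j+1}\sigma$. We get $\ell$ distinct marks, all within $4B^{\ell+1}\sigma\le\gamma/2$ of the decisive one. These chains are disjoint for different decisive marks. So there are at most $Q/\ell$ decisive marks.

Take $Q=\lfloor c_0\log^2N/\log\log N\rfloor$, with $c_0>0$ small enough that $Q/\ell\le\frac14\log_2N$. Then $|J|\ge1/(3\sqrt N)$ throughout.

Suppose that the algorithm stops after at most $Q/2$ queries, and consider its output.

- If $t_1\le a+\frac23|J|$, raise $a$ to that value.
- Otherwise, if $t_4\ge a+\frac13|J|$, lower $b$ to that value.
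- Otherwise, leave $J$ as it is.

Shrinking $J$ changes neither the answers given nor the functions $X_k$. In each case, Claim 5.2 shows that the output is not $\epsilon$-envy-free for the resulting instance. Since $\log N=\Theta(\log(1/\epsilon))$, this proves Theorem 5.1. ∎

## 6 Conclusions

With value queries, three agents cost one binary search, and four or five agents cost two nested ones. With additive valuations and cut queries, the second search is unnecessary for four agents [MS26]. We have shown that it is needed for five, up to a $\log\log$ factor.

*Open questions:* Our Robertson–Webb bound falls short of the upper bound by that factor, and it covers only deterministic algorithms. The loss arises because each dodge may use only an $O(1/Q)$ share of the available slope. We do not know whether a better adversary avoids this or a better algorithm exploits it. The main question left by [MS26] also remains: do polylogarithmically many queries suffice for six agents? Theorem 4.1 shows that at least $\Omega(\log^2(1/\epsilon))$ value queries are needed.

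## References

[BN22] S. Brânzei and N. Nisan. The query complexity of cake cutting. NeurIPS 2022. arXiv:1705.02946.

[CLY24] X. Chen, Y. Li and M. Yannakakis. Computing a fixed point of contraction maps in polynomial queries. STOC 2024.

[DQS12] X. Deng, Q. Qi and A. Saberi. Algorithmic solutions for envy-free cake cutting. *Operations Research* 60(6), 2012.

[EPRY20] K. Etessami, C. H. Papadimitriou, A. Rubinstein and M. Yannakakis. Tarski's theorem, supermodular games, and the complexity of equilibria. ITCS 2020. Full version: arXiv:1909.03210.

[FHLT26] A. Filos-Ratsikas, A. Hollender, M. Latifian and G. Tyrovolas. Envy-free cake-cutting for five agents. arXiv:2611.33149, 2026.

[HR25] A. Hollender and A. Rubinstein. Envy-free cake-cutting for four agents. *Journal of the ACM*, 2025. arXiv:2311.02075.

[KRS26] Y. Kawase, B. Roy and M. A. Sanpui. PPAD-completeness of contiguous envy-free cake cutting with additive valuations. arXiv:2610.19690, 2026.

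[MS26] S. Mackenzie and M. Suzuki. Nearly settling the complexity of connected $\varepsilon$-envy-free cake cutting. arXiv:2611.20890, 2026.

[Str80] W. Stromquist. How to cut a cake fairly. *American Mathematical Monthly* 87(8), 1980.

[Str08] W. Stromquist. Envy-free cake divisions cannot be found by finite protocols. *Electronic Journal of Combinatorics* 15, 2008.

[Woo80] D. R. Woodall. Dividing a cake fairly. *Journal of Mathematical Analysis and Applications* 78(1), 1980.
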